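\documentclass{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title[Quasi-polynomial networks for Coulomb ground states]{Neural networks of quasi-polynomial size for Coulomb ground states of insulating chain molecules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Barron regularity gives approximation rates for electronic wave functions whose exponents are independent of the number $N$ of electrons, but the known constants grow at least exponentially with $N$. We remove this growth for insulating chain molecules. Consider the three-dimensional Coulomb Hamiltonian with point nuclei. Suppose that the nuclei lie in a tube of bounded width and polynomial length, that their charge per unit length is bounded, and that the spectral gap above the ground state is bounded below. We prove that the ground state is approximated with total error $\eps$ by a network with $\exp\big((\log(N/\eps))^{O(1)}\big)$ parameters. This holds in $H^1$ and in energy for a recurrent network acting on the sorted electrons, and in $L^2$ for a ReLU network. The proof establishes an entanglement area law, up to logarithms, for this continuum system. The basis set is not fixed in advance and the interaction is neither screened nor regularized.
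\end{abstract}
\maketitle

\section{Introduction}
The wave function of a molecule with $N$ electrons depends on $3N$ variables, and the cost of standard discretizations of the Schr\"odinger equation is exponential in $N$. This curse of dimensionality (CoD) has motivated wave functions parametrized by neural networks, which are very accurate in practice \cite{CT,HZE,HSN,PSMF}. A basic question is whether such networks provably escape the CoD for the electronic Schr\"odinger equation, and for which molecules.

The analysis of this question has centered on the spectral Barron spaces $\mc B^s$, whose elements have a Fourier transform integrable against $(1+|\xi|^2)^{s/2}$. Shallow networks approximate these functions at a rate whose exponent is independent of the dimension \cite{Barron}. Yserentant \cite{YsB} and Ming and Yu \cite{MY} proved that electronic eigenfunctions belong to $\mc B^s$ for $s<1$. However, the bound for the Barron norm of a normalized eigenfunction in \cite[Theorem 2.4]{MY} grows at least exponentially with $N$. So does the number of neurons that it guarantees for a prescribed error.

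This work studies the dependence on $N$. We consider
\begin{equation}\label{eq:H}
\mc H=-\sum_{i=1}^N\Delta_i-\sum_{i=1}^NU(x_i)+\sum_{i<j}\frac1{|x_i-x_j|},\qquad U(x)=\sum_\nu\frac{Z_\nu}{|x-R_\nu|},
\end{equation}
with $Z_\nu>0$, acting on antisymmetric functions of $\mathbf x_i=(x_i,s_i)\in\mb R^3\times\{\uparrow,\downarrow\}$. We shall prove that the exponential dependence disappears when the nuclei form a chain and the ground state has a spectral gap. This is the setting of insulating polymers and wires.

\subsection{Related works}
Convergence rates independent of $N$ were first derived from mixed Sobolev regularity \cite{YsBook}, and much faster rates hold for Gaussian expansions \cite{SY}. The Barron theory of \cite{YsB,MY} has since been sharpened. Removing a Jastrow factor raises the regularity to every order below $2$ \cite{Eh,MY2}, and mixed Barron regularity was proved in \cite{MY3}. These results describe the limit $\eps\to0$ for a fixed molecule and give no subexponential bound in $N$. For expansions in product functions such a bound cannot be expected. Exact antisymmetry already forces exponentially many terms \cite{WHL}, and tensor powers of a non-Gaussian fermionic state need exponentially many Gaussian states, and hence Slater determinants \cite{RS,WWLL}.

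For spin chains with a gap, Hastings \cite{Ha} proved an area law and deduced that the ground state is close to a matrix product state of polynomial size. A different proof, based on polynomial approximations of the ground state projection, was developed in \cite{ALV,AKLV}. Kuwahara and Saito \cite{KS} extended it to bounded interactions that decay like $r^{-\alpha}$ with $\alpha>2$, with quasi-polynomial size. Certain lattice models with infinite-dimensional sites are treated in \cite{Ali,ATBSW,KK}. Matrix product states can be emulated by deep networks \cite{SSC}, and they have long been used with success for chain molecules \cite{WM,HCC}.

These theorems do not apply to \eqref{eq:H}. The interaction decays only like $r^{-1}$. The kinetic energy couples neighboring regions by an unbounded operator. Moreover, the Coulomb cusps make the momentum distribution decay only algebraically, so an accurate discretization has local terms whose norms are powers of $N/\eps$, while the gap stays of order one.

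\subsection{Our contributions}
The first result is an approximation theorem. For a chain of fixed width and gap and of length polynomial in $N$, Theorems \ref{thm:main} and \ref{thm:relu} give networks with
\[
\exp\big((\log(N/\eps))^{O(1)}\big)
\]
parameters and error $\eps$. This is the error of the whole normalized wave function and of the total energy, not an error per electron. To our knowledge, it is the first subexponential bound at fixed total accuracy for the ground states of a class of extended molecules with Hamiltonian \eqref{eq:H}.

The second result, Theorem \ref{thm:area}, bounds the entanglement entropy across every plane perpendicular to the chain by a power of $\log N$. Together with Theorem \ref{thm:main}, it justifies the matrix product ansatz of quantum chemistry for these molecules directly from the continuum equation.

The proof has two main new steps. First, we show that the gap confines the $k$-th electron along the chain to a box of polylogarithmic size. This is a quantitative form of Kohn's picture of an insulator \cite{Kohn,SWM}. In terms of the sorted electrons, the Coulomb interaction becomes a dipole interaction with decay $r^{-3}$. Second, we treat the unbounded couplings by complex analysis. After a smooth splitting of space, they are first-order operators. We regard a Chebyshev polynomial of the Hamiltonian as the solution of a discrete wave equation and continue it analytically in the coupling constants. An energy estimate shows that each coupling effectively occurs only polylogarithmically often, although the degree is a power of $N/\eps$.

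We borrow the overlap argument from \cite{ALV}, the use of Chebyshev polynomials with many cuts from \cite{AKLV}, and the removal of interactions between distant blocks from \cite{KS}. Sorting as a way to impose antisymmetry is also known; see \cite{Hu}.

\subsection{Notations and preliminary}
We write $x=(t,x^\perp)$, where $t$ is the first coordinate. A \emph{slab} is a set $J=\{a\le t\le b\}$ with $b-a\ge1$. We denote the $L^2$ norm by $\|\cdot\|$, include spin sums in all integrals, and set
\[
\mc T_J(u)=\sum_{i=1}^N\int_{\{x_i\in J\}}|\nabla_iu|^2 .
\]
The letter $C$ denotes absolute constants that may change from line to line.

We use the following standard facts; see \cite{LS} for the first three.
\begin{enumerate}
\item Hardy's inequality and reflection give $\|\,|\cdot-y|^{-1}f\|_{L^2(J)}\le C\|f\|_{H^1(J)}$ for all slabs $J$ and all $y\in\mb R^3$.
\item The Lieb--Thirring inequality states that $\int\rho^{5/3}\le C\operatorname{Tr}(-\Delta\gamma)$ for a one-particle operator $0\le\gamma\le1$ with density $\rho$.
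\item The bottom of the spectrum of \eqref{eq:H} is nonincreasing in $N$, because electrons can be sent to infinity. It equals $0$ for $N=0$.
\item Consider a real tensor of order $n$. Its $k$-th unfolding is the matrix whose rows are labeled by the first $k$ indices. If all unfoldings have rank at most $D$, the tensor is a product $\mathsf A_1(i_1)\cdots\mathsf A_n(i_n)$ of matrices of size at most $D\times D$. If its Euclidean norm is at most $1$, successive singular value decompositions give factors with entries in $[-1,1]$. If each unfolding is within Frobenius distance $\eta$ of a matrix of rank $D$, the tensor is within $\sqrt n\,\eta$ of such a product \cite[Theorems 2.1 and 2.2]{Os}.
\end{enumerate}

We state the results in \S\ref{sec:main}. We localize the electrons in \S\ref{sec:loc}, discretize the Hamiltonian in \S\ref{sec:disc}, and prove the low-rank estimate in \S\ref{sec:rank}. The proofs are completed in \S\ref{sec:proofs} and Appendix \ref{app:relu}, and \S\ref{sec:concl} lists open problems.

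\section{Main results}\label{sec:main}
We work under the following assumption.

\begin{assumption}\label{ass}
Let $N\ge2$, $L,\lambda\ge1$ and $0<g\le1$.
\begin{enumerate}
\item The nuclei lie in $Q=[0,L]\times[-\lambda,\lambda]^2$, and each set $\{j\le t<j+1\}$, $j\in\mb Z$, contains nuclear charge at most $\lambda$.
\item The bottom $E$ of the spectrum of $\mc H$ is a simple eigenvalue, and there is no spectrum in $(E,E+g)$.
\end{enumerate}
\end{assumption}

We assume neither periodicity, nor neutrality, nor a minimal distance between nuclei, and there is no confining potential. Let $\Psi$ be the normalized real ground state. For $0<\eps\le1/2$ we put
\begin{equation}\label{eq:kappa}
M=\frac{8\lambda LN}{g\eps},\qquad \kappa=\frac\lambda g\log M .
\end{equation}
Since $M\ge16$ and $2\le\kappa\le M^2$, absolute prefactors can be absorbed into $\kappa^C$ and $M^C$.

\subsection{Approximation of the ground state}
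We use the explicit orthonormal orbitals $\phi_1,\dots,\phi_{n_o}$ of \S\ref{sec:disc}. They are windowed cosines times spin functions, ordered along the chain. For an $N$-element set $I$ of indices, $\Phi_I$ is the normalized Slater determinant of these orbitals in increasing order.

\begin{theorem}\label{thm:main}
Under Assumption \ref{ass}, there is a real normalized antisymmetric function $\Psi_\eps$ such that
\[
\|\Psi-\Psi_\eps\|_{H^1}\le\eps,\qquad E\le\la\Psi_\eps,\mc H\Psi_\eps\ra\le E+\eps,
\]
which has both of the following forms, with $n_o\le M^C$ and matrices of size at most $\exp(\kappa^C)$.
\begin{enumerate}
\item It is a matrix product state: $\Psi_\eps=\sum_{|I|=N}\mathsf A_1(1_I(1))\cdots\mathsf A_{n_o}(1_I(n_o))\,\Phi_I$.
\item If the permutation $\pi$ sorts the electrons so that $t_{\pi(1)}<\dots<t_{\pi(N)}$, then
\begin{equation}\label{eq:sorted}
\Psi_\eps(\mathbf x_1,\dots,\mathbf x_N)=\sgn(\pi)\,G_1(\mathbf x_{\pi(1)})\,G_2(\mathbf x_{\pi(2)})\cdots G_N(\mathbf x_{\pi(N)}),
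\end{equation}
where the entries of the matrices $G_k$ are linear combinations of $\phi_1,\dots,\phi_{n_o}$.
\end{enumerate}
\end{theorem}

In both products the first factor is a row and the last is a column. Formula \eqref{eq:sorted} is a recurrent network of depth $N$, which reads the electrons from left to right and updates a hidden vector. Its total number of parameters is at most $\exp(\kappa^C)$. Standard feed-forward networks achieve the same size.

\begin{theorem}\label{thm:relu}
Under Assumption \ref{ass}, there is a compactly supported ReLU network $\mc N$ with at most $\exp(\kappa^C)$ neurons and weights, whose inputs are the positions and spins, such that $\|\Psi-\mc N\|\le\eps$.
\end{theorem}

\subsection{An area law}
Fix a plane $\{t=a\}$. For $0\le k\le N$, restrict $\binom Nk^{1/2}\Psi$ to the set where $t_1,\dots,t_k<a<t_{k+1},\dots,t_N$, and view it as an integral kernel between the two groups of variables. The singular values of these $N+1$ kernels, listed together as $\sigma_1\ge\sigma_2\ge\cdots$, are the Schmidt coefficients of $\Psi$ across the plane.

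\begin{theorem}\label{thm:area}
Under Assumption \ref{ass}, for every $a\in\mb R$ and $0<\eps\le1/2$,
\[
\sum_{k>\exp(\kappa^C)}\sigma_k^2\le\eps^2,\qquad\text{and}\qquad -\sum_k\sigma_k^2\log\sigma_k^2\le\Big(\frac\lambda g\log\frac{16\lambda LN}g\Big)^C .
\]
\end{theorem}

\begin{remark}
The bounds remain quasi-polynomial when $\lambda/g$ is polylogarithmic in $N$, and subexponential when $\lambda/g\le N^c$ for a small absolute $c>0$. They are not polynomial, and we have not optimized $C$. As in the lattice area laws, the gap is a hypothesis, and we do not verify it for a particular polymer. The theorems concern representation and do not provide a training algorithm.
\end{remark}

\section{Localization of the electrons}\label{sec:loc}
From now on, Assumption \ref{ass} is in force. We write $\mb P$ and $\mb E$ for probability and expectation with density $|\Psi|^2$, and $\rho$ for the one-particle density of $\Psi$.

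The nuclei within distance $2$ of a unit slab have total charge at most $C\lambda$, and the others contribute at most $C\lambda\log(L+2)$ to $U$ in that slab. Hardy's inequality gives
\begin{equation}\label{eq:U}
\|Uf\|_{L^2(J)}\le\kappa^C\|f\|_{H^1(J)}
\end{equation}
for every slab $J$ and for $J=\mb R^3$. Hence $U\le-\frac12\Delta+\kappa^C$ and $-N\kappa^C\le E\le0$. It follows that
\begin{equation}\label{eq:form}
\tfrac12\|u\|_{H^1}^2-M^C\|u\|^2\le\la u,(\mc H-E)u\ra\le M^C\|u\|_{H^1}^2,\qquad \|\Psi\|_{H^2}\le M^C .
\end{equation}
The first lemma bounds the kinetic energy in a region by the excitation energy and the number of electrons in that region.

\begin{lemma}\label{lem:kin}
Let $\chi,\tilde\chi$ be real Lipschitz functions on $\mb R^3$ with $\chi^2+\tilde\chi^2=1$. For antisymmetric $u\in H^1$,
\[
\frac12\sum_i\|\nabla_i(\chi(x_i)u)\|^2\le\la u,(\mc H-E)u\ra+\sum_i\big\la u,(\kappa^C\chi^2+|\nabla\chi|^2+|\nabla\tilde\chi|^2)(x_i)u\big\ra .
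\]
\end{lemma}

\begin{proof}
For $S\subset\{1,\dots,N\}$, let $u_S=u\prod_{i\in S}\chi(x_i)\prod_{i\notin S}\tilde\chi(x_i)$. The IMS localization formula gives
\[
\sum_S\la u_S,\mc Hu_S\ra=\la u,\mc Hu\ra+\sum_i\big\la u,(|\nabla\chi|^2+|\nabla\tilde\chi|^2)(x_i)u\big\ra .
\]
Drop the repulsion terms that involve an electron of $S$. Since $u_S$ is antisymmetric in the remaining variables, their energy is at least $E\|u_S\|^2$. Thus the left side is at least $E\|u\|^2+\sum_i\la\chi(x_i)u,(-\Delta_i-U(x_i))\chi(x_i)u\ra$. The bound $U\le-\frac12\Delta+\kappa^C$ completes the proof.
\end{proof}

For any bounded real Lipschitz function $F$ on $\mb R^{3N}$, the eigenvalue equation gives
\begin{equation}\label{eq:gs}
\la F\Psi,(\mc H-E)F\Psi\ra=\mb E|\nabla F|^2 .
\end{equation}
If $F$ is symmetric, the gap turns this into the Poincar\'e inequality $g\Var F\le\mb E|\nabla F|^2$. The following consequence is the argument of Gromov and Milman \cite{GM}.

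\begin{lemma}\label{lem:conc}
If $F$ is symmetric and $1$-Lipschitz with median $m$, then $\mb P(|F-m|>r)\le2e^{-r\sqrt g/3}$ for all $r\ge0$.
\end{lemma}

\begin{proof}
Let $h=\sqrt{2/g}$, $a\ge m$ and $F'=\min\{(F-a)_+,h\}$. Since $F'$ vanishes with probability at least $1/2$, we have $\Var F'\ge\frac12\mb EF'^2$. The Poincar\'e inequality gives $\mb P(F\ge a+h)\le\mb P(a<F<a+h)$, that is, $\mb P(F\ge a+h)\le\frac12\mb P(F>a)$. Iterate this, and repeat the argument for $-F$.
\end{proof}

Next we show that the electrons stay near the nuclei. The bare potential $U$ decays too slowly for the usual decay estimates to give this. We use instead that the force of a chain decays, and that the outermost electron can be moved outward without increasing its repulsion.

\begin{lemma}\label{lem:conf}
Let $e$ be one of the six signed coordinate vectors, and let $p(x)=x\cdot e-\max_{y\in Q}y\cdot e$. Any median $r$ of $p_*=\max_ip(x_i)$ satisfies $r\le\kappa^C$.
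\end{lemma}

\begin{proof}
Let $b=C_1\kappa$ with a large absolute constant $C_1$. By Lemma \ref{lem:conc}, $\mb P(p_*>r+b)\le1/M$. We may assume $r\ge2b\log M$. Define
\[
F=\big(e^{(p(x_1)-r)/b}-M^{-1}\big)_+\,\zeta(p_*),
\]
where $\zeta$ equals $1$ below $r+b$, vanishes above $r+2b$, and is linear in between. On the support of $F$,
\begin{equation}\label{eq:supp}
r-b\log M\le p(x_1)\le p_*\le r+2b .
\end{equation}
With probability at least $1/4$ we have $r\le p_*\le r+b$. By symmetry, this gives $\mb EF^2\ge1/(8N)\ge1/M$. Also $|\nabla F|\le Cb^{-1}(F+M^{-1}+1_{\{p_*>r+b\}})$. By \eqref{eq:gs},
\begin{equation}\label{eq:Fen}
\la F\Psi,\mc HF\Psi\ra\le(E+Cb^{-2})\|F\Psi\|^2 .
\end{equation}

Fix $\mathbf x_1$. Then $u=(F\Psi)(\mathbf x_1,\cdot)$ is an antisymmetric function of $N-1$ electrons. Put $s=4b\log M$ and $x'=x_1+se$. Let $f$ be a normalized orbital that is radial about $x'$, is supported in the ball of radius $b$ about $x'$, and has $\|\nabla f\|^2\le Cb^{-2}$. If $u\ne0$, then by \eqref{eq:supp} this ball lies in $\{p>r+2b\}$. It therefore contains no nucleus and no electron of $u$.

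The $N$-electron state $u\wedge f$, normalized to have norm $\|u\|$, is supported in $\{p_*>r+2b\}$. Its squared overlap with $\Psi$ is at most $\|u\|^2/2$, so its energy is at least $(E+g/2)\|u\|^2$. There is no exchange term with $f$, and Newton's theorem gives
\[
(E+g/2)\|u\|^2\le\Big\la u,\Big(\mc H_{N-1}+Cb^{-2}-U(x')+\sum_{j\ge2}\frac1{|x'-x_j|}\Big)u\Big\ra ,
\]
where $\mc H_{N-1}$ is the Hamiltonian of electrons $2,\dots,N$.

By \eqref{eq:supp}, $p(x_j)-p(x_1)\le s/2$, and therefore $|x'-x_j|\ge|x_1-x_j|$. Summing over the unit slabs gives $|\nabla U|\le C\lambda/p$ where $p\ge1$. Hence $U(x_1)-U(x')\le C\lambda s/r$. We may thus replace $x'$ by $x_1$ in the last display at the cost $C\lambda s\|u\|^2/r$. Integrate over $\mathbf x_1$, add the nonnegative kinetic energy of the first electron, and use \eqref{eq:Fen}. This yields
\[
g/2\le Cb^{-2}+C\lambda s/r .
\]
For large $C_1$ the first term is at most $g/4$, so $r\le C\lambda s/g\le\kappa^C$.
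\end{proof}

Let $y_1,\dots,y_N$ be the electron positions sorted by their first coordinate.

\begin{proposition}\label{prop:loc}
For every $C_0\ge1$ there are an integer $4\le\ell\le\kappa^C$ and numbers $-\ell\le m_1\le\dots\le m_N\le L+\ell$, at most $\kappa^C$ of which lie in any unit interval, such that the points $\bar y_k=(m_k,0,0)$ satisfy
\[
\mb P\Big(\max_k|y_k-\bar y_k|_\infty>\ell\Big)\le M^{-C_0}.
\]
Here $C$ depends only on $C_0$.
\end{proposition}

\begin{proof}
The first coordinate of $y_k$ is a symmetric $1$-Lipschitz function of the configuration. Let $m_k$ be its smallest median. Lemmas \ref{lem:conc} and \ref{lem:conf} and a union bound give all the assertions except the one on unit intervals.

For that assertion, apply Lemma \ref{lem:kin} to $\Psi$ with $\chi=\frac12e^{-|t-a|}$, so that $|\nabla\chi|,|\nabla\tilde\chi|\le\chi$. Let $m=\int\chi^2\rho$, and let $\gamma$ be the one-particle density matrix of $\Psi$. The Lieb--Thirring inequality for $\chi\gamma\chi$ gives $\int(\chi^2\rho)^{5/3}\le\kappa^Cm$. Outside the box $\{|t-a|\le\log M,\ |x^\perp|_\infty\le\ell\}$, the mass of $\chi^2\rho$ is at most $1$. H\"older's inequality in the box gives $m\le1+\kappa^Cm^{3/5}$, so $m\le\kappa^C$.

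Thus the expected number of electrons in any unit slab is at most $\kappa^C$. If $[a,a+1]$ contains $n$ of the $m_k$, then the slab $\{a-\ell\le t\le a+1+\ell\}$ contains at least $n$ electrons with probability at least $1/2$. Hence $n\le\kappa^C$.
\end{proof}

\section{Discretization of the Hamiltonian}\label{sec:disc}
\subsection{The Galerkin space}
Let $\theta(s)=\sin\big(\frac\pi4(1+\sin\pi s)\big)$ for $|s|\le1/2$, extended by $0$ on the left and by $1$ on the right. Then $\theta\in W^{2,\infty}$ and $\theta(s)^2+\theta(-s)^2=1$. The local cosines
\[
\varphi_{j,\nu}(t)=\sqrt2\,\theta(t-j)\,\theta(j+1-t)\cos\big(\pi(\nu+\tfrac12)(t-j)\big),\qquad j\in\mb Z,\ \nu=0,1,\dots,
\]
form an orthonormal basis of $L^2(\mb R)$ \cite{CM,AWW}, and $\varphi_{j,\nu}$ is supported in $[j-\frac12,j+\frac32]$. The orthogonal projection onto the span of those with $j\ge a$ is
\begin{equation}\label{eq:proj}
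(p_af)(a+s)=\theta(s)^2f(a+s)+\theta(s)\theta(-s)f(a-s).
\end{equation}
The coefficients of $f$ with index $j$ are obtained by multiplying $f$ by the window, folding evenly at $j$ and oddly at $j+1$, and expanding in the Neumann--Dirichlet eigenfunctions of $(j,j+1)$. For $f\in H^2$, the folded function satisfies these boundary conditions. Conversely, each block of the expansion is a window times a trigonometric series. Consequently,
\begin{equation}\label{eq:norms}
\|f\|_{H^k}^2\asymp\sum_{j,\nu}(1+\nu)^{2k}|\la\varphi_{j,\nu},f\ra|^2,\qquad k=0,1,2 .
\end{equation}

Products $\varphi_{j,\nu_1}\otimes\varphi_{j_2,\nu_2}\otimes\varphi_{j_3,\nu_3}$ with a spin function form an orthonormal basis of orbitals. We call $j$ the \emph{site} of the orbital and order the orbitals by site. Given $\Lambda\le M^C$, let $\phi_1,\dots,\phi_{n_o}$ be the orbitals with
\[
-3\ell\le j\le L+3\ell,\qquad |j_2|,|j_3|\le\ell+2,\qquad \nu_1,\nu_2,\nu_3\le\Lambda .
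\]
Then $n_o\le M^C$. A set $I$ of $N$ such orbitals is \emph{admissible} if its sorted sites $j_{(1)}\le\dots\le j_{(N)}$ satisfy $|j_{(k)}-m_k|\le\ell+2$ for all $k$. Let $\mc V$ be the span of the admissible $\Phi_I$, and let $H$ be the compression of $\mc H$ to $\mc V$. We record three consequences of the definition.
\begin{enumerate}
\item[(a)] On the support of any $u\in\mc V$, we have $|y_k-\bar y_k|_\infty\le2\ell$ for all $k$. In particular, each unit slab contains at most $\kappa^C$ electrons.
\item[(b)] Each site holds at most $\kappa^C$ orbitals of an admissible set. So a site has at most $d=\exp(\kappa^C)$ possible occupations.
\item[(c)] Admissibility consists of an upper and a lower bound, for each $a$, on the number of orbitals of $I$ at sites $j\le a$.
\end{enumerate}

\begin{lemma}\label{lem:gal}
For every $C_1\ge1$, one can choose $C_0$ and $\Lambda\le M^C$ so that the following holds. The lowest eigenvalue of $H$ lies in $[E,E+g/100]$, all the others are at least $E+g$, and a normalized real ground state $\psi$ of $H$ satisfies $\|\Psi-\psi\|_{H^1}\le M^{-C_1}$. Moreover, $\|H\|\le M^C$ and $\|u\|_{H^1}\le M^C\|u\|$ on $\mc V$, where $C$ depends only on $C_1$.
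\end{lemma}

\begin{proof}
Expand $\Psi=\sum c_I\Phi_I$ in the complete basis, and let $w_I$ be the sum of $(1+|\nu|)^2$ over the orbitals of $I$. By \eqref{eq:norms} and \eqref{eq:form}, $\sum w_I^2|c_I|^2\le M^C$.

Let $u$ be the part of $\Psi$ orthogonal to $\mc V$. A determinant that is not admissible either contains a frequency above $\Lambda$, or is supported in the exceptional set of Proposition \ref{prop:loc}. Hence $\|u\|^2\le M^C\Lambda^{-4}+M^{-C_0}$. By \eqref{eq:norms} and the Cauchy--Schwarz inequality, $\|u\|_{H^1}^2\le M^C\|u\|$.

Let $E'$ be the lowest eigenvalue of $H$. The trial function $\Psi-u$ and \eqref{eq:form} give $0\le E'-E\le M^C\|u\|$. The gap gives $\|\Psi-\psi\|^2\le2(E'-E)/g$ for the right sign of $\psi$. By \eqref{eq:form} again, $\|\Psi-\psi\|_{H^1}^2\le M^C(E'-E)$. None of these exponents depends on $C_0$ or $\Lambda$, so it suffices to take $C_0$ and $\log\Lambda/\log M$ large. The bound on the other eigenvalues is the min-max principle, and the last assertions follow from \eqref{eq:norms} and \eqref{eq:form}.
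\end{proof}

We fix $C_1$ to be a sufficiently large absolute constant. All exponents are then absolute.

\subsection{Cuts and local operators}
The \emph{cut} $a\in\mb Z$ separates the sites $j\le a$ from the sites $j>a$. The coefficients of $u\in\mc V$ form a matrix $c$, whose rows and columns are labeled by the occupations on the left and on the right. We write $\rank_au$ for its rank. By (b),
\begin{equation}\label{eq:move}
\rank_au\le d^{|a-a'|}\rank_{a'}u .
\end{equation}
Since the total number of electrons is $N$, every constraint in (c) can be read off from the left occupation alone or from the right occupation alone. We keep only the rows and columns that satisfy their constraints. Then $\mc V$ is the space of all matrices that vanish unless the two electron numbers add up to $N$. These matrices are block diagonal, so their singular value decompositions can be taken inside $\mc V$. We call a map $c\mapsto A_-cA_+$, with fixed matrices $A_\pm$, \emph{elementary}. Such a map does not increase the rank.

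Let $S$ be an interval of sites or a union of two disjoint intervals. We say that an operator $X$ on $\mc V$ is \emph{supported in $S$} if its matrix elements $\la\Phi_I,X\Phi_{I'}\ra$ have two properties.
\begin{itemize}
\item They vanish unless $I$ and $I'$ agree outside $S$ and have the same number of orbitals in each interval of $S$.
\item Otherwise they depend only on the occupations of $S$ in $I$ and $I'$, and on the number of orbitals to the left of each interval.
\end{itemize}
If $S$ lies on one side of a cut, then $X$ acts as $c\mapsto A_-c$ or as $c\mapsto cA_+$. For the right side, this uses again that the total number is $N$. If $S$ has sites on both sides, we say that $X$ \emph{straddles} the cut. By specifying the two occupations of $S$ and the at most two numbers, we then write $X$ as a sum of at most $(N+1)^2d^{2|S|}$ elementary maps.

\begin{proposition}\label{prop:struct}
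There is an integer $\beta\le\kappa^C$ with $\beta\ge\max\{2,1/g,\log d,\log(1+\|H\|)\}$, and a decomposition of $H$ into self-adjoint terms with assigned supports, such that the following holds. Let $a_1<\dots<a_q$ be cuts with spacing $w\ge100\beta$, and let $V_i$ be the sum of any collection of terms that straddle $a_i$.
\begin{enumerate}
\item Each $V_i$ is a sum of at most $e^\beta$ elementary maps for the cut $a_i$.
\item For all $u\in\mc V$, $\sum_{i=1}^q\|V_iu\|^2\le\beta\la u,(H-E+q)u\ra$.
\item The norms of the terms that straddle two or more of the cuts add up to at most $q\beta/w$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Kinetic energy.} The Laplacian connects only equal or adjacent sites. Its on-site parts are terms that straddle no cut. The part connecting sites $a$ and $a+1$ is supported in $\{a,a+1\}$. It is the compression of $\sum_ik_i$, where, with $p=p_{a+1}$ acting on the variable $t$,
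\[
k=-p\Delta(1-p)-(1-p)\Delta p=[\Delta,p](1-2p).
\]
Reflections commute with $\Delta$. Hence \eqref{eq:proj} shows that $k$ is of first order: $kf$ is supported in $J=\{|t-a-1|\le\frac12\}$, and $\|kf\|\le C\|f\|_{H^1(J)}$. By (a), at each point at most $\kappa^C$ of the functions $k_iu$ are nonzero. The Cauchy--Schwarz inequality shows that this term, denoted by $X$, satisfies
\begin{equation}\label{eq:first}
\|Xu\|^2\le\kappa^C\big(\mc T_J(u)+\|u\|^2\big),\qquad u\in\mc V .
\end{equation}

\emph{Potential energy.} Put $v(x)=1/|x|$. Call $k$ and $l$ \emph{far} if $|m_k-m_l|>10\ell$, and \emph{near} otherwise. Up to a constant, the potential equals $\sum_kB_k+\sum_{k<l\text{ far}}W_{kl}$, where
\begin{align*}
B_k&=-U(y_k)+\frac12\sum_{l\ne k\text{ near }k}v(y_k-y_l)+\sum_{l\text{ far from }k}v(y_k-\bar y_l),\\
W_{kl}&=v(y_k-y_l)-v(y_k-\bar y_l)-v(\bar y_k-y_l)+v(\bar y_k-\bar y_l).
\end{align*}
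The compressions of these functions are the remaining terms. We attach the constant to an on-site term.

By (a), $y_k$ is determined by the electrons in the slab $\{|t-m_k|\le2\ell\}$ and by the number of electrons to the left of that slab. Orbitals whose sites are at distance greater than $\ell$ from a slab vanish on it and lie entirely on one side of it. In a matrix element between determinants, they enter only through their number on the left. Therefore $B_k$ is supported in $\{|j-m_k|\le13\ell\}$, and $W_{kl}$ is supported in $\{|j-m_k|\le3\ell\}\cup\{|j-m_l|\le3\ell\}$. There are at most $M^C$ terms, and each support has at most $C\ell$ sites. This proves (1).

Since each unit interval contains at most $\kappa^C$ of the $m_l$, the last sum in $B_k$ is at most $\kappa^C$ on the support of $\mc V$. The other terms involve only the at most $\kappa^C$ electrons in $J=\{|t-m_k|\le12\ell\}$. The Cauchy--Schwarz inequality, \eqref{eq:U} and Hardy's inequality show that $B_k$ satisfies \eqref{eq:first} with this slab.

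The function $W_{kl}$ is a mixed second difference of $v$, so (a) gives $\|W_{kl}\|\le C\ell^2|m_k-m_l|^{-3}$. For a given cut, at most $\kappa^C(n+\ell)$ of the straddling pairs have $n\le|m_k-m_l|<n+1$. Hence, for $r\ge1$,
\begin{equation}\label{eq:tail}
\sum\big\{\|W_{kl}\|:\ W_{kl}\text{ straddles the cut},\ |m_k-m_l|\ge r\big\}\le\kappa^C/r .
\end{equation}
Take $\beta\ge\ell$. A term that straddles two of the cuts is then a $W_{kl}$ with $|m_k-m_l|\ge w/2$. This proves (3).

Finally, let $J_i=\{|t-a_i|\le30\ell\}$. These slabs are disjoint. By \eqref{eq:first} and \eqref{eq:tail}, $\|V_iu\|^2\le\kappa^C(\mc T_{J_i}(u)+\|u\|^2)$. Apply Lemma \ref{lem:kin} with $\chi=1$ on $\bigcup J_i$ and $\chi=0$ at distance greater than $1$ from this set, with $|\nabla\chi|,|\nabla\tilde\chi|\le C$. Together with (a), it gives
\[
\sum_i\mc T_{J_i}(u)\le2\la u,(H-E)u\ra+q\kappa^C\|u\|^2 .
\]
This proves (2).
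\end{proof}

\section{Low-rank approximation across a cut}\label{sec:rank}
In this section we fix a cut $a=a_1$ and write $\rank$ for $\rank_a$. Let $H'$ be obtained from $H$ by deleting a possibly empty collection of terms whose norms add up to at most $g/100$. Let $\psi'$ be its normalized ground state, and let $A=H'-\min\operatorname{spec}H'$. By Lemma \ref{lem:gal},
\begin{equation}\label{eq:pert}
A\ge g/2\ \text{ on }\{\psi'\}^\perp,\qquad H-E\le A+1,\qquad |\la\psi,\psi'\ra|\ge0.9 .
\end{equation}

The next lemma is the key estimate. The gain comes from the factor $\sqrt q$ in \eqref{eq:Knorm}, together with the division by $q$ in \eqref{eq:Krank}.

\begin{lemma}\label{lem:filter}
Let $a_1<\dots<a_q$ have spacing $w\ge100\beta$, and suppose that no term of $H'$ straddles two of these cuts. Let $\tau\ge1$ be an integer and $\Gamma=\beta\log(2q\tau)$. There is a self-adjoint operator $K$ on $\mc V$ with
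\begin{equation}\label{eq:shrink}
K\psi'=\psi',\qquad \|Ku\|\le2e^{-\tau\sqrt g/3}\|u\|\quad\text{for }u\perp\psi' .
\end{equation}
Moreover, $K=\sum_\alpha K_\alpha$ is a sum over at most $e^{C\Gamma q}$ multi-indices $\alpha\in\mb N_0^q$, where
\begin{align}
\|K_\alpha\|&\le2^{-|\alpha|}\exp\big(C\tau\sqrt{\beta q}+C\Gamma\big),\label{eq:Knorm}\\
\rank(K_\alpha u)&\le\exp\big(2\beta(q-1)w+C\Gamma(q+|\alpha|/q)\big)\rank u .\label{eq:Krank}
\end{align}
\end{lemma}

\begin{proof}
Let $V_i$ be the sum of the terms of $H'$ that straddle $a_i$. For $z\in\mb C^q$, put $A(z)=A+\sum_i(z_i-1)V_i$. Let $\omega^2=2\beta q$, let $h^{-1}$ be the smallest positive integer with $h^2(\|A\|+\omega^2)\le1$, and let $n=\tau/h$. Then $\log(1/h)$ and $\log(n+1)$ are at most $C\Gamma$. With the Chebyshev polynomial $T_n$, define
\[
K(z)=\frac{T_n\big(1-\frac{h^2}2(A(z)-g/2)\big)}{T_n(1+h^2g/4)}=\sum_{|\alpha|\le n}z^\alpha K_\alpha,\qquad K=K(1,\dots,1).
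\]
The inequality $T_n(1+x)\ge\frac12(1+\sqrt{2x})^n$ shows that the denominator is at least $\frac12e^{\tau\sqrt g/3}$. Since $|T_n|\le1$ on $[-1,1]$, this proves \eqref{eq:shrink}.

\emph{The norm bound.} Let $|z_i|\le2$ for all $i$. Introduce the energy norm $|u|=\|(A+\omega^2)^{1/2}u\|$ and the operator $Y=A(z)-A-g/2-\omega^2$. Proposition \ref{prop:struct}(2) and \eqref{eq:pert} give
\[
\|Yu\|\le3\sqrt q\,\Big(\sum_i\|V_iu\|^2\Big)^{1/2}+(g/2+\omega^2)\|u\|\le5\omega|u| .
\]
Define the self-adjoint operator $0<\vartheta\le\pi/3$ by $\cos\vartheta=1-\frac{h^2}2(A+\omega^2)$. The argument of $T_n$ is $\cos\vartheta-\frac{h^2}2Y$. The vectors $u_k=T_k(\cos\vartheta-\frac{h^2}2Y)u_0$ solve the discrete wave equation
\[
u_{k+1}-2\cos\vartheta\,u_k+u_{k-1}=-h^2Yu_k,\qquad u_1=\cos\vartheta\,u_0-\tfrac{h^2}2Yu_0 .
\]
Variation of constants gives
\[
u_k=\cos(k\vartheta)u_0-\frac{h^2}2\,\frac{\sin k\vartheta}{\sin\vartheta}\,Yu_0-h^2\sum_{j=1}^{k-1}\frac{\sin(k-j)\vartheta}{\sin\vartheta}\,Yu_j .
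\]
Since $\sin^2\vartheta\ge\frac{h^2}2(A+\omega^2)$, we obtain
\[
|u_k|\le|u_0|+\sqrt2\,h\sum_{j<k}\|Yu_j\|\le|u_0|+8h\omega\sum_{j<k}|u_j| .
\]
Hence $|u_n|\le e^{8\omega\tau}|u_0|$. As $\|u\|\le|u|\le h^{-1}\|u\|$ and the denominator of $K(z)$ is at least $1$, we have $\|K(z)\|\le h^{-1}e^{8\omega\tau}$. Cauchy's estimate on the polydisc of radius $2$ proves \eqref{eq:Knorm}.

\emph{The rank bound.} Given $\alpha$, choose $i$ with $k:=\alpha_i\le|\alpha|/q$, and fix the variables $z_j$, $j\ne i$. At the cut $a_i$, the operator $A(z)-z_iV_i$ acts as $c\mapsto A_-c+cA_+$, because none of its terms straddles that cut. The coefficient of $z_i^k$ in $K(z)$ is a linear combination of words with $k$ factors $V_i$ and $k+1$ powers of this map, each of degree at most $n$. Left and right multiplications commute. So each of these powers is a linear combination of the same $(n+1)^2$ elementary maps $c\mapsto A_-^rcA_+^s$, $0\le r,s\le n$. By Proposition \ref{prop:struct}(1), the coefficient is a sum of at most $(n+1)^{2(k+1)}e^{\beta k}$ elementary maps.

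By polynomial interpolation in the other variables, $K_\alpha$ is a linear combination of $(n+1)^{q-1}$ such coefficients. Thus $K_\alpha$ multiplies $\rank_{a_i}$ by at most $\exp(C\Gamma(q+k))$. Two applications of \eqref{eq:move}, with $|a_i-a|\le(q-1)w$, prove \eqref{eq:Krank}.
\end{proof}

Let $\sigma$ be the largest singular value of the coefficient matrix of $\psi'$ at the cut $a$. Choose a unit vector $u_0\in\mc V$ of rank one with $\la\psi',u_0\ra=\sigma$. The singular value decomposition gives
\begin{equation}\label{eq:svd}
|\la\psi',u\ra|\le\sigma\sqrt{\rank u}\,\|u\|,\qquad u\in\mc V .
\end{equation}
We first use a single cut to turn overlap into accuracy.

\begin{lemma}\label{lem:amp}
For $0<\eta\le1/10$, there is $u\in\mc V$ with $\|u-\psi'\|\le\eta$ and $\log\rank u\le\big(\beta\log\frac1{\sigma\eta}\big)^C$.
\end{lemma}

\begin{proof}
Let $\Theta=\log\frac1{\sigma\eta}$. Apply Lemma \ref{lem:filter} with $q=1$ and $\tau=\lceil C\beta\Theta\rceil$. Then \eqref{eq:shrink} gives $\|\sigma^{-1}Ku_0-\psi'\|\le\eta/2$. By \eqref{eq:Knorm}, there is $k\le(\beta\Theta)^C$ with $\sum_{\alpha>k}\|K_\alpha\|\le\sigma\eta/2$. Take $u=\sigma^{-1}\sum_{\alpha\le k}K_\alpha u_0$ and use \eqref{eq:Krank}.
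\end{proof}

We now use many cuts to bound the overlap from below.

\begin{lemma}\label{lem:overlap}
Let $q=\beta^{C_2}$, where $C_2$ is a sufficiently large absolute integer, and let $w=100\beta^2q$. Let $H'$ be obtained by deleting the terms that straddle two or more of the cuts $a_i=a+(i-1)w$, $1\le i\le q$. Then $\sigma\ge\exp(-q^4)$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:struct}(3), the norms of the deleted terms add up to at most $g/100$. Apply Lemma \ref{lem:filter} with $\tau=q^4$. In this proof, the constants $C$ do not depend on $C_2$. We have $\Gamma\le C\beta\log q$. For large $C_2$, there are at most $e^{Cq^3}$ multi-indices, and
\[
\|K_\alpha\|\le2^{-|\alpha|}e^{C\tau\sqrt{\beta q}},\qquad \rank(K_\alpha u_0)\le r_\alpha:=e^{Cq^3+C\Gamma|\alpha|/q}\le e^{Cq^3}2^{|\alpha|}.
\]
Hence we can choose $k\le C\tau\sqrt{\beta q}$ such that
\[
\sum_{|\alpha|>k}\sqrt{r_\alpha}\,\|K_\alpha\|\le e^{-\tau}.
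\]
Put $u=\sum_{|\alpha|\le k}K_\alpha u_0$. We have $\la\psi',Ku_0\ra=\sigma$. Applying \eqref{eq:svd} to each discarded term gives $|\la\psi',u\ra|\ge\sigma(1-e^{-\tau})\ge\sigma/2$. Note that the error here is proportional to $\sigma$.

Next, \eqref{eq:shrink} gives $\|u\|\le\sigma+3e^{-\tau\sqrt g/3}$. Since $g\ge1/\beta$, for large $C_2$ we also have
\[
\log\rank u\le Cq^3+C\Gamma k/q\le C\tau\big(q^{-1}+\beta^{3/2}q^{-1/2}\log q\big)\le\tau\sqrt g/10 .
\]
Apply \eqref{eq:svd} to $u$ and cancel $\sigma$. We obtain
\[
\tfrac12\le e^{\tau\sqrt g/20}\big(\sigma+3e^{-\tau\sqrt g/3}\big).
\]
As $\tau\sqrt g$ is large, this implies $\sigma\ge e^{-\tau}$.
\end{proof}

\begin{proposition}\label{prop:rank}
For every cut $a$ and $0<\eta\le1/10$, there is $u\in\mc V$ with
\[
\|u-\psi\|\le\eta,\qquad \log\rank_au\le\big(\kappa\log(1/\eta)\big)^C .
\]
\end{proposition}

\begin{proof}
Take $H'$ as in Lemma \ref{lem:overlap}. Lemma \ref{lem:amp} with $\eta=1/10$ gives a vector $u'$ of rank at most $\exp(\kappa^C)$ within distance $1/10$ of $\psi'$. By \eqref{eq:pert}, $|\la\psi,u'\ra|\ge\|u'\|/2$. By \eqref{eq:svd} for $\psi$, the largest singular value of $\psi$ at the cut $a$ is at least $\exp(-\kappa^C)$. Now apply Lemma \ref{lem:amp} again, with $H'=H$.
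\end{proof}

\section{Proofs of the main results}\label{sec:proofs}
\begin{proof}[Proof of Theorem \ref{thm:main}]
View the coefficients of $\psi$ as a tensor of order $n_o$, indexed by the occupation numbers $1_I(\mu)\in\{0,1\}$. Each unfolding differs from a cut between sites by part of one site, which changes the rank by a factor at most $d$. Take $\eta=M^{-C_3}$ in Proposition \ref{prop:rank}, with a large absolute $C_3$. The tensor train theorem gives a matrix product with matrices of size at most $\exp(\kappa^C)$, within distance $\sqrt{n_o}\,\eta$ of $\psi$.

Project this vector onto $\mc V$. By (c), the indicator of admissibility is a matrix product of size $N+1$, which records the running number of electrons. So the projection multiplies the size by at most $N+1$, and it does not increase the error. Let $\Psi_\eps$ be the normalized result.

By Lemma \ref{lem:gal}, $\|\Psi-\Psi_\eps\|_{H^1}\le2M^{-C_1}$ if $C_3$ is large. Since
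\[
\la\Psi_\eps,(\mc H-E)\Psi_\eps\ra=\la\Psi_\eps-\Psi,(\mc H-E)(\Psi_\eps-\Psi)\ra,
\]
the energy estimate follows from \eqref{eq:form} and the choice of $C_1$. This proves (1). Let $D\le\exp(\kappa^C)$ bound the rank of $\Psi_\eps$ at all cuts.

To prove (2), write $\Psi_\eps=\sum_{\mu_1,\dots,\mu_N}T(\mu)\prod_k\phi_{\mu_k}(\mathbf x_k)$ with an antisymmetric tensor $T$ of norm $1$. Let $j(\mu_k)$ be the site of $\phi_{\mu_k}$. Suppose that $t_1<\dots<t_N$. In a nonzero summand, both $j(\mu_k)$ and the $k$-th smallest site are within $3/2$ of $t_k$. Admissibility then gives $|j(\mu_k)-m_k|\le3\ell$. On this sector we may therefore replace $T$ by
\[
T'(\mu)=T(\mu)\prod_k1_{\{|j(\mu_k)-m_k|\le3\ell\}} .
\]

Consider the $k$-th unfolding of $T'$. Fix the values of the at most $\kappa^C$ indices $\mu_l$ with $|m_l-m_k|\le4\ell$. In a nonzero entry, all earlier indices have sites to the left of the cut $\lfloor m_k\rfloor$, and all later indices have sites to its right. There is no inversion between these two groups, so the sign of the sorting permutation is a product of a row sign and a column sign. The resulting block is obtained from the coefficient matrix of $\Psi_\eps$ at that cut by selecting, repeating and rescaling rows and columns. Its rank is at most $D$.

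Summing over the fixed values, the unfolding has rank at most $n_o^{\kappa^C}D\le\exp(\kappa^C)$. Hence $T'(\mu)=\mathsf G_1(\mu_1)\cdots\mathsf G_N(\mu_N)$ with matrices of this size, whose entries lie in $[-1,1]$. Setting $G_k=\sum_\mu\mathsf G_k(\mu)\phi_\mu$ proves \eqref{eq:sorted} on the ordered sector. Antisymmetry gives it on the other sectors.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:area}]
The plane meets the interior of the supports of the orbitals of at most two adjacent sites. Fix the occupations of these two sites and the number of electrons to their left. This splits $\Psi_\eps$ into at most $(N+1)d^2$ parts. In each part, the coefficient matrix between the remaining left and right orbitals has rank at most $D$. Write each of the at most $\kappa^C$ fixed orbitals as the sum of its restrictions to the two half-spaces. This multiplies the number of parts by at most $2^{\kappa^C}$. Thus $\Psi_\eps$ has at most $\exp(\kappa^C)$ nonzero Schmidt coefficients across the plane, which proves the first estimate.

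Let $\kappa_0$ be the value of $\kappa$ for $\eps=1/2$. For $\eps=2^{-n}$ we have $\kappa\le n\kappa_0$. So the Schmidt coefficients split into groups numbered by $n\ge0$, where group $n$ has at most $\exp(((n+1)\kappa_0)^C)$ members and total weight $p_n\le4^{-n}$. The entropy is at most
\[
\sum_np_n\big((n+1)\kappa_0\big)^C-\sum_np_n\log p_n\le\kappa_0^C. \qedhere
\]
\end{proof}

Theorem \ref{thm:relu} follows by emulating \eqref{eq:sorted}. The details are in Appendix \ref{app:relu}.

\section{Conclusion and future work}\label{sec:concl}
We have shown that the ground states of insulating chain molecules are approximated by deep networks of quasi-polynomial size in $N$ and $1/\eps$, for the full Coulomb Hamiltonian in the continuum. Only $H^2$ regularity of the wave function was used. The favorable dependence on $N$ comes from the gap, through the localization of the sorted electrons and the low rank across each cut.

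Several questions remain. A polynomial bound would probably require screening estimates that replace the logarithmic bound on the bare nuclear potential by a constant. The algorithm of \cite{LVV} for gapped spin chains suggests that the approximation could also be computed in quasi-polynomial time. Finally, our exponent grows like a power of the width $\lambda$, so sheets and bulk solids require further ideas.

\appendix
\section{Emulation by ReLU networks}\label{app:relu}
\begin{proof}[Proof of Theorem \ref{thm:relu}]
Take the function \eqref{eq:sorted} for accuracy $\eps/2$, with matrices of size at most $D\le\exp(\kappa^C)$. It is supported in a box $[-M^C,M^C]^{3N}$. The entries of $G_k$ are bounded by $3n_o$. Hence the inputs in this box and all partial products are bounded by some $B$ with $\log B\le(N\kappa)^C$. Let $0<\delta<1/2$. We use three building blocks.

First, multiplication on $[-B,B]^2$ is approximated with error $\delta$ by a ReLU network of size $C\log(B/\delta)$ \cite[Proposition 3]{Ya}.

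Second, each orbital is built by products and compositions from affine maps, clipping, and sines and cosines on intervals of length at most $M^C$. Taylor polynomials and the multiplication network approximate it with error $\delta$ and size $(M\log(B/\delta))^C$.

Third, if $|t_i-t_j|\ge\delta$, then $b=\min\{1,(t_i-t_j)_+/\delta\}$ is the exact comparison bit. For $|z|\le B$,
\[
bz=(z-B(1-b))_+-(-z-B(1-b))_+ .
\]
So $N^2$ compare-and-exchange steps compute the sorted list, including the spins, and $\sgn(\pi)$. This computation is exact whenever the first coordinates are $\delta$-separated.

Compose these blocks according to \eqref{eq:sorted}. At $\delta$-separated inputs in the box, the error is at most $\delta B^C$. Clip the output to $[-B\zeta,B\zeta]$, where $0\le\zeta\le1$ is a piecewise linear function that equals $1$ on the box and vanishes outside its $\delta$-neighborhood. The remaining inputs at which the output can be nonzero have measure at most $\delta M^{CN}$, and there the error is at most $2B$.

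Thus the $L^2$ error is at most $\eps/2$ for a choice of $\delta$ with $\log(1/\delta)\le(N\kappa)^C$. The total size is at most $(MD\log(B/\delta))^C\le\exp(\kappa^C)$.
\end{proof}

\end{document}
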